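\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\eps{\varepsilon}
\def\sr{\mathscr{S}}
\def\Cor{\mathscr{C}}
\def\Rad{\mathscr{R}}

\numberwithin{equation}{section}

\begin{document}

\title[Correlation sequences along random sets]{Multiple correlation sequences along random sets and the multidimensional Szemer\'edi theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<a<2^{-d}$, and form a set $\sr\subset\N$ by selecting each $n$ independently with probability $n^{-a}$. We show that, almost surely, every multiple correlation sequence of every $\Z^d$-system has the same average along $\sr$ as along $\N$. In particular, every subset of $\Z^d$ of positive density contains a copy of every finite pattern, dilated by an element of $\sr$. The exponent does not depend on the pattern.
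\end{abstract}
\maketitle

\section{Introduction}

Fix a dimension $d\geq 1$ and a finite set $V=\{v_1,\dots,v_k\}\subset\Z^d$, which we call a \emph{pattern}. A measure-preserving action $(T^v)_{v\in\Z^d}$ on a probability space $(X,\mathscr{B},\mu)$, together with functions $F_1,\dots,F_k\in L^\infty(\mu)$, gives rise to the \emph{multiple correlation sequence}
\[ C(n):=\int_X T^{nv_1}F_1\cdots T^{nv_k}F_k\,d\mu .\]
We write $\Cor(V)$ for the set of all sequences arising in this way, from any system, with $\Vert F_i\Vert_\infty\leq 1$ for all $i$.

If $k=2$, the spectral theorem expresses $C$ as an integral of characters. Averages of $C$ along a sparse set are then governed by exponential sums, which are easy to estimate when the set is random. For $k\geq 3$ this route is not available. Correlation sequences agree with nilsequences up to an error which is small on average \cite{bhk,fra-nil}, but this says nothing about a set of density zero. Bri\"et and Green \cite{briet-green} showed, already for $V=\{0,1,2\}$, that the error cannot be made uniformly small, even by allowing integral combinations of nilsequences.

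Random sets are nevertheless expected to behave well. Suppose that each $n\in\N$ is placed in a set $\sr$ independently, with probability $\sigma_n$, where $\sigma_n$ is nonincreasing. Frantzikinakis \cite[Problem 31]{fra-open} asks for a proof that $\sr$ is almost surely good for multiple recurrence and convergence of commuting transformations whenever $n\sigma_n\rightarrow\infty$. This would give the multidimensional Szemer\'edi theorem with dilations in $\sr$.

Progress is usually measured by the range of $a$ for which one can take $\sigma_n=n^{-a}$. For $k$-term progressions in $\Z$, Christ \cite{christ} and Frantzikinakis, Lesigne and Wierdl \cite{flw1} obtained $a<2^{2-k}$. The latter authors then reached $a<1/k$ \cite{flw2}. Methods from the theory of locally decodable codes give $a<2/k$, by work of Bri\"et, Dvir and Gopi \cite{bdg} (see also \cite{briet-gopi}) and of Bri\"et and Castro-Silva \cite{bcs}. Recently Dahia \cite{dahia} obtained $a<c/\log\log k$, using the arithmetic Kakeya sets of Green and Ruzsa \cite{green-ruzsa}. All of these exponents tend to zero as the pattern grows.

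Our main theorem gives, in every dimension, one exponent which works for all patterns.

\begin{theorem}\label{main}
Let $d\geq 1$ and $0<a<2^{-d}$. Let $(\sigma_n)$ be nonincreasing with $n^{-a}\leq\sigma_n\leq 1$, let $\sr$ be the corresponding random set, and put $w_N:=\sum_{n\leq N}\sigma_n$. Then almost surely, for every finite $V\subset\Z^d$,
\[ \lim_{N\rightarrow\infty}\ \sup_{C\in\Cor(V)}\ \frac{1}{w_N}\Big|\sum_{n\leq N}(1_{\sr}(n)-\sigma_n)C(n)\Big|=0 .\]
\end{theorem}

This has the following consequences.

\begin{theorem}\label{ergodic}
With $\sr$ as in Theorem \ref{main}, the following hold almost surely.
\begin{enumerate}
\item For every $\Z^d$-system, every $k$, all $v_1,\dots,v_k\in\Z^d$ and all $F_1,\dots,F_k\in L^\infty(\mu)$, the averages
\[ \frac{1}{|\sr\cap[N]|}\sum_{n\in\sr\cap[N]}T^{nv_1}F_1\cdots T^{nv_k}F_k \]
converge in $L^2(\mu)$, to the same limit as the averages over $[N]$.
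\item For every $A\subset\Z^d$ of positive upper Banach density and every finite $V\subset\Z^d$, there are $x\in\Z^d$ and $n\in\sr$ with $x+nV\subset A$.
\end{enumerate}
\end{theorem}

There is also a finitary form.

\begin{theorem}\label{finite}
Let $0<a<2^{-d}$, let $\delta>0$ and let $V\subset\Z^d$ be finite. Choose each element of $[N]$ independently with probability $\rho\geq N^{-a}$. Then, with probability tending to $1$ as $N\rightarrow\infty$, every $A\subset[N]^d$ with $|A|\geq\delta N^d$ contains a set $x+nV$ with $n$ one of the chosen elements.
\end{theorem}

These results do not settle the problem of Frantzikinakis, which asks for much sparser sets. They are of interest when the pattern is large compared with the dimension, as it is for the grids $[m]^d$. For a simplex, which corresponds to $d$ commuting transformations each appearing once, we claim no improvement on earlier methods.

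\emph{Notation.} We put $[N]=\{1,\dots,N\}$. The symbol $\E_{x\in A}$ denotes an average over a finite set, and $\E$ by itself denotes the expectation of a random variable. The letter $\eta$ always stands for a family of independent uniform signs, independent of everything chosen before it. In Sections \ref{sec-outline} to \ref{sec-sparse}, asymptotic notation refers to the limit in which a prime $p$ tends to infinity with the other parameters fixed.

\section{Outline of the argument}\label{sec-outline}

We work in the group $G=\F_p^J$, where $J$ is a large constant and $p\rightarrow\infty$. Passing to the integers will cost only a constant factor.

Let $\kappa_1,\dots,\kappa_k$ be nonzero vectors spanning $\Q^r$, no two of them parallel. A \emph{flat} is a nonzero subspace spanned by some of the $\kappa_i$. Put
\[ E:=G^r=(\F_p^r)^J,\]
and call the $J$ components of a point $e\in E$ its \emph{blocks}. Only finitely many rational vectors, subspaces and matrices will be in use when we let $p$ tend to infinity. We may therefore reduce them all modulo $p$ without changing any dimension or rank. For a subspace $K\leq\Q^r$, let $K(G)$ be the group of those $e\in E$ whose blocks all lie in the reduction of $K$.

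An \emph{assignment} is a tuple $f=(f_1,\dots,f_k)$ of functions $E\rightarrow\{-1,1\}$ such that $f_i$ is constant on each coset of $\langle\kappa_i\rangle(G)$. The value of $f_i$ on one such coset is an \emph{entry} of $f$. For $R:E\rightarrow\R$ we write
\[ \Lambda(R;f):=\E_{e\in E}R(e)f_1(e)\cdots f_k(e),\qquad \Vert R\Vert:=\max_f\Lambda(R;f).\]
This is a seminorm. By multilinearity, the bound $|\Lambda(R;f)|\leq\Vert R\Vert$ remains true if the $f_i$ take values in $[-1,1]$.

A pattern $V\subset\Q^d$ which affinely spans $\Q^d$ corresponds to $r=d+1$ and $\kappa_i=(-v_i,1)$. Here we allow $d=0$. In this case we write $e=(x,s)$ with $x\in G^d$ and $s\in G$, so that $f_i$ is an arbitrary $\pm1$-valued function of $x+sv_i$. Functions on $G$ are regarded as functions on $E$ through the coordinate $s$. For $\nu:G\rightarrow[0,\infty)$, define
\[ \Rad(\nu):=\sup_{\psi:E\rightarrow[-1,1]}\E_\eta\Vert\eta\nu\psi\Vert,\qquad \eta=(\eta(s))_{s\in G}.\]
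By a \emph{random weight of density $\rho$} we mean $\nu=\rho^{-1}1_S$, where $S$ contains each element of $G$ independently with probability $\rho$. Everything will be deduced from the next result.

\begin{proposition}\label{model}
Let $d\geq 0$, let $V$ be a finite set affinely spanning $\Q^d$, and let $0<a<2^{-d}$. For every sufficiently large $J$, a random weight $\nu$ of density $\rho$ satisfies $\E\Rad(\nu)=o(1)$, uniformly for $|G|^{-a}\leq\rho\leq1$.
\end{proposition}

To prove this we start from an assignment maximising $\Lambda(\eta\nu\psi;f)$ and modify it, losing very little, until it can be described by $o(\rho|G|)$ bits. So few bits cannot correlate with $\rho|G|$ random signs.

The simplest modification replaces $f_i$ by the best response to the other functions, estimated from a small sample of each coset of $\langle\kappa_i\rangle(G)$. The sample may be translated by a linear function of the coset, and this function may be chosen separately in each block. We choose it so that, in some blocks, the points at which the other functions are read lie in a proper subspace. (A related use of blocks appears in the communication lower bound of Babai, G\'al, Kimmel and Lokam \cite{bgkl}, and Kakeya sets play a similar role in \cite{dahia}.) One step affects only a small proportion of the blocks, depending on $k$. But the step can be repeated until almost all blocks are affected, and this removes the dependence on $k$.

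For $d\geq2$ it is not enough to update one function at a time. One can multiply both $f_1$ and $f_2$ by any $\pm1$-valued function invariant in the directions $\kappa_1$ and $\kappa_2$, and such updates never forget this function. We must therefore update all the functions belonging to a flat at once. This is a nonlinear optimisation problem. In Section \ref{sec-heart} we show that, for a \emph{bounded} weight, it can be solved approximately by a rule which reads very few values of the weight, at places which we can control block by block.

Our weight is not bounded. However, induction on $d$ lets us replace it, for the purposes of a flat of dimension $j$, by a bounded function. The replacement is made separately on small windows, in which $s$ ranges over a coset of a subgroup of size about $\rho^{-2^{j-1}}$. The windows are the only significant cost. In Section \ref{sec-sparse} we find that about
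\[ \rho^{-1}\rho^{-2}\cdots\rho^{-2^{d-1}}=\rho^{1-2^d}\]
entries of the original assignment have to be remembered. This is less than $\rho|G|$ when $\rho>|G|^{-2^{-d}}$.

\section{Sampling and dense models}

We use two standard inequalities (see \cite{blm}). If $Z_s$ are finitely many independent bounded random vectors in a finite-dimensional seminormed space, then
\begin{equation}\label{sym} \E\Big\Vert\sum_s(Z_s-\E Z_s)\Big\Vert\leq 2\,\E\Big\Vert\sum_s\eta(s)Z_s\Big\Vert .\end{equation}
If $\mathscr{A}$ is a finite set of real vectors, then
\begin{equation}\label{max} \E\max_{\alpha\in\mathscr{A}}\Big|\sum_s\eta(s)\alpha_s\Big|\leq\sqrt{2\log(2|\mathscr{A}|)}\ \max_{\alpha\in\mathscr{A}}\Big(\sum_s\alpha_s^2\Big)^{1/2}.\end{equation}
In particular, \eqref{sym} shows that a random weight satisfies
\begin{equation}\label{unsigned} \E\Vert\nu-1\Vert\leq2\,\E\Rad(\nu).\end{equation}

The next lemma is a form of the dense model theorem of Green and Tao \cite{green-tao}. The proof is that of Gowers \cite{gowers} and of Reingold, Trevisan, Tulsiani and Vadhan \cite{rttv}.

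\begin{lemma}\label{dense}
For each $\delta>0$ there is a constant $C_\delta$ with the following property. If $g,\nu:E\rightarrow\R$ satisfy $|g|\leq\nu$, then there is $R:E\rightarrow[-1,1]$ with $\Vert g-R\Vert\leq\delta+C_\delta\Vert\nu-1\Vert$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the convex hull of the products $f_1\cdots f_k$. It contains $\pm1$ and is closed under multiplication. By the minimax theorem,
\[ \min_R\Vert g-R\Vert=\max_{\phi\in\Phi}\E_e(g\phi-|\phi|)\leq\max_{\phi\in\Phi}\E_e(\nu-1)|\phi| .\]
Choose a polynomial $q$ with $|q(t)-|t||\leq\delta/2$ on $[-1,1]$. Replacing $|\phi|$ by $q(\phi)$ changes the last average by at most $\frac{\delta}{2}\E_e(\nu+1)\leq\delta+\frac{\delta}{2}\Vert\nu-1\Vert$. Every power of $\phi$ lies in $\Phi$, so $|\E_e(\nu-1)q(\phi)|$ is at most $\Vert\nu-1\Vert$ times the sum of the absolute values of the coefficients of $q$.
\end{proof}

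For each $g$ we fix, once and for all, a function $R:E\rightarrow[-1,1]$ minimising $\Vert g-R\Vert$, and call it the \emph{dense model} of $g$. We will compute dense models from a small random part of the data.

\begin{lemma}\label{subsample}
Fix $\nu=\rho^{-1}1_S$ and $\psi:E\rightarrow[-1,1]$. Let $S'$ contain each element of $S$ independently with probability $\tau$, put $\nu':=(\rho\tau)^{-1}1_{S'}$, and let $R$ be the dense model of $\nu'\psi$. Then for every $\delta>0$
\[ \E\Vert\nu\psi-R\Vert\leq\delta+\E\big(2\Rad(\nu')+C_\delta\Vert\nu'-1\Vert\big).\]
\end{lemma}

\begin{proof}
The function $\nu'\psi$ is a sum, over $s\in S$, of independent random functions, and its mean is $\nu\psi$. By \eqref{sym},
\[ \E\Vert\nu\psi-\nu'\psi\Vert\leq2\,\E\Vert\eta\nu'\psi\Vert\leq2\,\E\Rad(\nu').\]
Now apply Lemma \ref{dense} to $\nu'\psi$.
\end{proof}

Note that the bound does not depend on $\psi$.

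\section{The heart of the argument}\label{sec-heart}

In this section all weights are bounded, and $\kappa_1,\dots,\kappa_k$ are any vectors as in Section \ref{sec-outline}. If $\Q^r=K\oplus Y$, we write $\pi_{K,Y}$ for the projection with kernel $K$ and image $Y$.

\begin{definition}[Scheme]
A \emph{scheme} consists of a countable probability space $\Theta$ and finite sets $\mathscr{B}_1,\dots,\mathscr{B}_k$, whose elements are called \emph{branches}. Each branch $b\in\mathscr{B}_i$ comes with a flat $K_b$ containing $\kappa_i$, called its \emph{trace}, and with a rational $r\times r$ matrix $P_b(\theta)$ for each $\theta\in\Theta$.

Let $c$ be a positive function on the set of subspaces of $\Q^r$. The scheme is \emph{$c$-rich} if
\[ \P\big(P_b(\theta)=\pi_{K_b,Y}\big)\geq c(Y)\]
for every branch $b$ and every complement $Y$ of $K_b$.
\end{definition}

Given a sequence $\theta_1,\theta_2,\dots$ in $\Theta$, we let $P_b$ act on $E$ by applying $P_b(\theta_l)$ to the $l$th block.

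\begin{definition}[Local solver]
A scheme is an \emph{$\eps$-local solver} if the following holds for almost every sequence $(\theta_l)\in\Theta^{\N}$, for every sufficiently large $J$, and then for all sufficiently large $p$. There is a random \emph{seed}, which determines a set $\Omega\subset E$ with $|\Omega|\leq|G|^\eps$ and a rule associating an assignment $f$ to each $R:E\rightarrow[-1,1]$, such that:
\begin{enumerate}
\item[(L1)] for all $i$ and $e$, the value $f_i(e)$ is determined by the seed and the numbers $R(P_be+\omega)$ with $b\in\mathscr{B}_i$ and $\omega\in\Omega$;
\item[(L2)] $\E\Lambda(R;f)\geq\Vert R\Vert-o(1)$, uniformly in $R$, the expectation being over the seed.
\end{enumerate}
\end{definition}

\begin{proposition}\label{solver}
There is a positive function $c$, depending only on $\kappa_1,\dots,\kappa_k$, such that for every $\eps>0$ there is a $c$-rich $\eps$-local solver.
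\end{proposition}

It is essential for the induction that $c$ does not depend on $\eps$. Richness will be used through the following observation.

\begin{lemma}\label{compose}
Let $K_1,\dots,K_m\leq\Q^r$, and let $Y$ be a complement of $K:=K_1+\dots+K_m$. Then there are complements $Y_l$ of the $K_l$ such that $\pi_{K_m,Y_m}\cdots\pi_{K_1,Y_1}=\pi_{K,Y}$.
\end{lemma}

\begin{proof}
By induction it suffices to treat $m=2$. Choose $K'\leq K_2$ with $K=K_1\oplus K'$. Put $Y_1:=K'\oplus Y$, and let $Y_2$ be any complement of $K_2$ containing $Y$. The product annihilates $K_1$ and $K'$, and is the identity on $Y$.
\end{proof}

We prove Proposition \ref{solver} by induction on $r$. If $r=1$ then $k=1$, and an assignment is a single sign. Take one branch, with trace $\Q$ and matrix $0$. Let the seed consist of $\lfloor|G|^\eps\rfloor$ independent uniform points of $E$, let $\Omega$ be the set of these points, and output the sign of the sum of $R$ over the sample. This has the required properties.

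From now on let $r\geq2$, and assume the proposition in all smaller dimensions. We first describe some constructions which will be used again in Section \ref{sec-sparse}. They depend on a parameter $\eps'>0$. \vspace*{8pt}

\emph{Solvers for flats.} Let $K\neq\Q^r$ be a flat. After fixing a basis of $K$, the inductive hypothesis gives a $c_K$-rich $\eps'$-local solver for those $\kappa_i$ which lie in $K$, with $c_K$ independent of $\eps'$. We extend it to $\Q^r$. Fix a probability distribution giving positive mass to every complement $Y_0$ of $K$. Add an independent choice of $Y_0$ to $\theta$, and replace each matrix $P_b(\theta)$ by $P_b(\theta)\oplus\mathrm{id}_{Y_0}$.

Suppose that $Y$ is a complement of $K_b$ in $\Q^r$. Then $Y\cap K$ is a complement of $K_b$ in $K$. Any complement $Y_0$ of $Y\cap K$ in $Y$ is a complement of $K$ in $\Q^r$, and
\[ \pi_{K_b,Y\cap K}\oplus\mathrm{id}_{Y_0}=\pi_{K_b,Y}.\]
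So the extended scheme is $c'_K$-rich, where $c'_K$ is again positive and independent of $\eps'$.

The complements chosen in the $J$ blocks give a decomposition $E=K(G)\oplus E_0$. Given $R:E\rightarrow[-1,1]$, we apply the solver on $K(G)$ to each of the functions $R(y+\cdot)$, $y\in E_0$, always with the same seed. This produces functions $f_i$ on $E$, for $\kappa_i\in K$, which satisfy (L1) for the extended scheme. By (L2), the quantity
\begin{equation}\label{flat-value} \E_{e}R(e)\prod_{i:\kappa_i\in K}f_i(e)\end{equation}
has expectation within $o(1)$ of its largest possible value, because it can be maximised on each coset of $K(G)$ separately. We call this the \emph{$K$-solver}. \vspace*{8pt}

\emph{Updates, sweeps and paths.} Given $R:E\rightarrow[-1,1]$ and an assignment $f$, a \emph{$K$-update} applies the $K$-solver to the weight $R\prod_{i:\kappa_i\notin K}f_i$, and replaces the $f_i$ with $\kappa_i\in K$ by the output. The old functions are competitors in \eqref{flat-value}, so the expected decrease in $\Lambda(R;f)$ is at most $o(1)$.

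For $1\leq j\leq r-1$, a \emph{$j$-sweep} consists of two passes through the list of all flats of dimension $j$, with one update for each flat in each pass. Let $L$, depending only on the $\kappa_i$, be an upper bound for the number of updates in a sweep.

In any sequence of updates, each update has its own independent seed and its own copy of the relevant scheme. We take the product of the probability spaces of these schemes, so that matrices belonging to different updates are independent.

A \emph{path} begins after the last update, holding some index $i$, and travels backwards in time. It passes unchanged through any $K$-update with $\kappa_i\notin K$. At a $K$-update with $\kappa_i\in K$ it takes a branch $b\in\mathscr{B}_i$ of the scheme of that update. It then either \emph{stops}, or continues with a new index $i'$ such that $\kappa_{i'}\notin K$. A path which never stops is \emph{complete}. The number of paths is finite and does not depend on $J$ or $p$.

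Suppose that a path takes the branches $b_1,\dots,b_m$, in this order. Its \emph{matrix} is $P:=P_{b_m}\cdots P_{b_1}$, and its \emph{trace} is $K_{b_1}+\dots+K_{b_m}$. Starting from $e\in E$, it \emph{reaches} the points obtained by applying in turn the maps $e\mapsto P_{b_l}e+\omega_l$, where $\omega_l$ lies in the set $\Omega$ of the corresponding update. These points have the form $Pe+\omega$, where the \emph{offset} $\omega$ lies in a set of size at most $|G|^{m\eps'}$ depending only on the path and the seeds.

Repeated use of (L1) shows that the final value $f_i(e)$ is determined by three things: the seeds, the values of $R$ at the points reached by paths which stop, and the entries of the initial assignment at the points reached by complete paths. Here the paths start from $e$ with index $i$.

\begin{lemma}\label{paths}
There are a positive function $c'$ and a number $\gamma\in(0,1)$, both independent of $\eps'$, such that the following hold for $1\leq j\leq r-1$.
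\begin{enumerate}
\item Consider the part of a path lying within one $j$-sweep. If it has trace $U$, and $Y$ is a complement of $U$, then its matrix equals $\pi_{U,Y}$ with probability at least $c'(Y)$.
\item If a path crosses $n$ consecutive $j$-sweeps without stopping, then with probability at least $1-(1-\gamma)^n$ the matrix of this part of the path has rank at most $r-j-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There are at most $L$ branches, and their matrices are independent. By Lemma \ref{compose} and richness, the probability in question is bounded below by a positive number depending only on $Y$ and on the sequence of traces. There are only finitely many sequences of at most $L$ flats, so we may take the minimum.

(2) We claim that a path crossing a whole $j$-sweep has, within that sweep, a trace $U$ of dimension at least $j+1$. Travelling backwards, the path crosses the second pass and then the first. Suppose that it holds the index $i$ at some moment of the second pass, including the moment of leaving it. Then it goes on to take a branch in $\mathscr{B}_i$ within the sweep, since it cannot change its index without doing so, and the first pass includes a flat containing $\kappa_i$. Hence $\kappa_i\in U$.

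If $\dim U\leq j$, then $U$ lies in a flat $K$ of dimension $j$. When the path meets the $K$-update of the second pass, its index $i$ satisfies $\kappa_i\in U\subset K$. It therefore moves to an index $i'$ with $\kappa_{i'}\notin K$. But we have just seen that $\kappa_{i'}\in U$. This contradiction proves the claim.

Fix a complement of each flat, and let $\gamma<1$ be a positive lower bound for $c'$ on these complements. By (1), each of the $n$ sweeps independently contributes a factor of rank at most $r-j-1$ with probability at least $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{solver}]
Let $\eps>0$. Choose $n\geq1$ with $(1-\gamma)^n<\eps/(10r)$, and then put $\eps':=\eps/(10nL)$. This order of choices is legitimate because $\gamma$ does not depend on $\eps'$. Consider a sequence of $n$ consecutive $(r-1)$-sweeps, and let $\Theta$ be the product space attached to it.

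By Lemma \ref{paths}(2), the matrix of a complete path is nonzero with probability less than $\eps/(10r)$. By the strong law of large numbers, for almost every $(\theta_l)$ and all large $J$, each complete path has a nonzero matrix in at most $\eps J/(10r)$ blocks. Its matrix then maps $E$ onto a set of size at most $|G|^{\eps/10}$. We may also assume that $(\theta_l)$ and $J$ are admissible for the solver of every update. Each path has at most $|G|^{\eps/10}$ offsets.

It follows that, given the seeds, the outcome of the sweeps depends on the initial assignment only through a set of $O(|G|^{\eps/5})$ entries, and this set does not depend on $R$. Let $\mathscr{G}$ be a family of $\exp(O(|G|^{\eps/5}))$ assignments realising all possible values of these entries. For $g\in\mathscr{G}$, let $f^g$ be the outcome of the sweeps started at $g$. Starting at a maximiser of $\Lambda(R;\cdot)$ produces one of the $f^g$, and each of the boundedly many updates loses $o(1)$ in expectation. Therefore
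\[ \E\max_{g\in\mathscr{G}}\Lambda(R;f^g)\geq\Vert R\Vert-o(1).\]

The new seed consists of the seeds of the updates together with $M:=\lceil|G|^{\eps/2}\rceil$ further independent uniform points $e_1,\dots,e_M\in E$. The new rule outputs $f^g$, where $g\in\mathscr{G}$ is the first element, in some fixed order, which maximises
\[ \frac1M\sum_{m=1}^MR(e_m)f^g_1(e_m)\cdots f^g_k(e_m).\]
By \eqref{sym} and \eqref{max}, the largest difference over $g\in\mathscr{G}$ between this average and $\Lambda(R;f^g)$ has expectation $O((|G|^{\eps/5}/M)^{1/2})=o(1)$. This proves (L2).

Let $\mathscr{B}_i$ consist of the paths which begin with index $i$ and stop, with their matrices and traces, together with one extra branch having matrix $0$ and trace $\Q^r$. Let $\Omega$ consist of all offsets of paths which stop, the points $e_m$, and all points reached from the $e_m$ by paths which stop. Then $|\Omega|=O(|G|^{3\eps/5})$, which is at most $|G|^\eps$ for large $p$. The choice of $g$ depends only on $R|_\Omega$, which the extra branch reads. Given $g$, the value $f^g_i(e)$ depends only on values of $R$ read by the other branches. This proves (L1).

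Finally we check richness. The trace of each branch in $\mathscr{B}_i$ is a flat containing $\kappa_i$. A path which stops within the last sweep is covered by Lemma \ref{paths}(1). A path which crosses the last sweep has trace $\Q^r$, whose only complement is $0$, and its matrix vanishes with probability at least $\gamma$ by Lemma \ref{paths}(2). The matrix of the extra branch always vanishes. So we may take $c:=\min(c',\gamma)$, which does not depend on $\eps$.
\end{proof}

\section{Sparse weights}\label{sec-sparse}

We now prove Proposition \ref{model}, by induction on $d$. If $d=0$ then $\Vert R\Vert=|\E_sR(s)|$. Hence $\Rad(\nu)\leq|S|^{1/2}/(\rho|G|)$, whose expectation is at most $(\rho|G|)^{-1/2}=o(1)$. So let $d\geq1$ and $r=d+1$. \vspace*{8pt}

\emph{Parameters.} Choose $a<a_1<a_2<2^{-d}$, and put
\[ \beta:=1-2^da_2>0,\qquad \tau:=|G|^{a-a_1}=o(1).\]
Let $\gamma$ and $L$ be as in Section \ref{sec-heart}. Choose $n\geq1$ with $(1-\gamma)^n<\beta/(3d^2)$, and put $\eps':=\beta/(3dnL)$.

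We will carry out stages $1,2,\dots,d$, in this order, where stage $j$ consists of $n$ consecutive $j$-sweeps. Call a block \emph{exceptional} for a complete path if, for some $j$, the matrix of the part of the path in stage $j$ has rank greater than $d-j$ in that block. By Lemma \ref{paths}(2), each block is exceptional with probability less than $\beta/(3d)$. We may therefore fix the sequence $(\theta_l)$ so that, for all large $J$, every solver is available and every complete path has at most $\beta J/(3d)$ exceptional blocks. We also assume that $d\leq\beta J/3$.

For $1\leq j\leq d$, put $h_j:=\lceil2^{j-1}a_2J\rceil\leq J$, and let $H_j\leq G$ be the span of the first $h_j$ coordinate vectors. Put also $h_0:=0$ and $h_{d+1}:=J$. \vspace*{8pt}

\emph{Windows.} Let $K$ be a flat of dimension $j\leq d$. A \emph{window} for $K$ is a coset $A$ of the group $K(H_j)$, which consists of the elements of $K(G)$ supported on the first $h_j$ blocks.

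The functional $s$ takes the value $1$ on every $\kappa_i$. We may thus identify $K$ with $\Q^{j-1}\times\Q$ in such a way that $s$ is the last coordinate. The $\kappa_i\in K$ then correspond to a pattern affinely spanning $\Q^{j-1}$. On choosing a base point, $A$ becomes a copy of $H_j^{j-1}\times H_j$, on which $s$ runs over a coset of $H_j$. We write $\Vert\cdot\Vert_A$ and $\Rad_A$ for the quantities of Section \ref{sec-outline} attached to this smaller pattern and the group $H_j$. Assignments restrict to assignments on each window, so for every $g:E\rightarrow\R$ and every $f$ we have
\begin{equation}\label{window} \Big|\E_eg(e)\prod_{i:\kappa_i\in K}f_i(e)\Big|\leq\E_A\Vert g\Vert_A,\end{equation}
where the last average is over all windows for $K$.

Observe that
\[ \rho\tau\geq|G|^{-a_1}\geq|H_j|^{-(a_1/a_2)2^{-(j-1)}} .\]
If $J$ is large then so is $h_j$, and the inductive hypothesis applies in dimension $j-1$. Together with \eqref{unsigned}, it shows that a random weight $\nu'$ on $G$ of density $\rho\tau$ satisfies
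\begin{equation}\label{ind} \E\Rad_A(\nu')=o(1),\qquad \E\Vert\nu'-1\Vert_A=o(1),\end{equation}
uniformly in $A$ and $\rho$. \vspace*{8pt}

\emph{The process.} Fix $\nu=\rho^{-1}1_S$ and $\psi:E\rightarrow[-1,1]$. For each choice of signs $\eta$, start with an assignment maximising $\Lambda(\eta\nu\psi;\cdot)$ and carry out the $d$ stages, modifying each $K$-update as follows. Put
\[ g:=\eta\nu\psi\prod_{i:\kappa_i\notin K}f_i .\]
Choose a new random set $S'\subset S$, keeping each element independently with probability $\tau$. Let $R:E\rightarrow[-1,1]$ be the function whose restriction to each window $A$ is the dense model, with respect to $\Vert\cdot\Vert_A$, of the restriction of $\tau^{-1}1_{S'}g$. Apply the $K$-solver to $R$, and replace the $f_i$ with $\kappa_i\in K$ by the output. Write $f^*$ for the assignment at the end of the process.

We first show that little is lost. Apply \eqref{window} to $g-R$, once with the old functions and once with the new. This shows that, in expectation over its seed, an update decreases $\Lambda(\eta\nu\psi;f)$ by at most $2\E_A\Vert g-R\Vert_A+o(1)$. The set $S'$ is independent of $\eta$ and of all earlier choices, so we may apply Lemma \ref{subsample} on each window. Summing over the updates gives, for any $\delta>0$,
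\begin{equation}\label{loss} \E_\eta\Vert\eta\nu\psi\Vert\leq\E\Lambda(\eta\nu\psi;f^*)+2dnL\delta+\Delta_\delta(\nu)+o(1).\end{equation}
Here $\Delta_\delta(\nu)$ is the sum, over the updates, of
\[ 2\,\E_A\E_{S'}\big(2\Rad_A(\nu')+C_\delta\Vert\nu'-1\Vert_A\big),\qquad\nu'=(\rho\tau)^{-1}1_{S'} .\]
It does not depend on $\psi$, and the term $o(1)$ is uniform in $\nu$ and $\psi$. When $\nu$ is a random weight of density $\rho$, each $\nu'$ is a random weight of density $\rho\tau$. So \eqref{ind} gives $\E\Delta_\delta(\nu)=o(1)$ for each fixed $\delta$. \vspace*{8pt}

\emph{Counting the outcomes.} Fix the seeds and the sets $S'$, and let $S^*$ be the union of these sets. The process uses $\eta$ only through $\eta|_{S^*}$ and through the initial assignment. We claim that it uses only $O(|G|^{1-a_2})$ entries of the initial assignment, in positions which do not depend on $\eta$.

Dependencies are traced by paths, as before. The only change is that a value of $R$ now depends on the other functions throughout a window. Thus a branch $b$ taken in stage $j$ leads from $e$ to the points
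\[ P_be+\omega+u,\]
where $\omega\in\Omega$ and $u$ is supported on the first $h_j$ blocks. Fix a complete path, ending with index $i$. The terms $\omega$ together contribute one of at most $|G|^{dnL\eps'}=p^{\beta J/3}$ offsets. It remains to count the cosets of $\langle\kappa_i\rangle(G)$ which can be contributed by the starting point $e\in E$ and the terms $u$. We do this block by block.

Every block has at most $p^d$ possible values modulo $\kappa_i$. Now consider a block $l$ which is not exceptional, with $h_j<l\leq h_{j+1}$ and $1\leq j\leq d$. The path meets the stages in the order $d,d-1,\dots,1$. The terms $u$ from stages $j,\dots,1$ vanish in block $l$. The point $e$ and the terms $u$ from stages $d,\dots,j+1$ are all acted on by the matrix of the part of the path in stage $j$. In block $l$ this matrix has rank at most $d-j$, and it is followed by a fixed linear map. So there are at most $p^{d-j}$ possible values in this block.

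The number of entries reached by the path is therefore at most $p^t$, where
\begin{align*}
t&=\sum_{j=0}^d(d-j)(h_{j+1}-h_j)+d\cdot\frac{\beta J}{3d}+\frac{\beta J}{3}=\sum_{j=1}^dh_j+\frac{2\beta J}{3}\\
&\leq(2^d-1)a_2J+d+\frac{2\beta J}{3}\leq(1-a_2)J .
\end{align*}
There are $O(1)$ paths, so the claim follows.

As $\eta$ varies, $f^*$ thus ranges over a family of at most $\exp(|S^*|+O(|G|^{1-a_2}))$ assignments. For any fixed assignment $f$ we have $\Lambda(\eta\nu\psi;f)=\sum_{s\in S}\eta(s)\alpha_s$, with $|\alpha_s|\leq1/(\rho|G|)$. By \eqref{max},
\[ \E_\eta\Lambda(\eta\nu\psi;f^*)\ll\frac{(|S^*|+|G|^{1-a_2})^{1/2}|S|^{1/2}}{\rho|G|}.\]
This bound does not depend on $\psi$ either. We insert it into \eqref{loss}, take the supremum over $\psi$, and then take the expectation over $S$. Since $\E|S|=\rho|G|$ and $\E|S^*|\leq dnL\tau\rho|G|$, the Cauchy--Schwarz inequality gives
\[ \E\Rad(\nu)\leq O\big((\tau+|G|^{a-a_2})^{1/2}\big)+2dnL\delta+o(1).\]
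As $\delta$ is arbitrary, this proves Proposition \ref{model}. \qed

\section{Putting everything together}

We first transfer Proposition \ref{model} to the integers.

\begin{proposition}\label{integers}
Let $V\subset\Z^d$ be finite, let $0<a<2^{-d}$ and let $N^{-a}\leq\rho\leq1$. Let $\xi_1,\dots,\xi_N$ be independent $\{0,1\}$-valued random variables with $\E\xi_n\leq\rho$. Then
\[ \E\sup_{C\in\Cor(V)}\Big|\sum_{n\leq N}(\xi_n-\E\xi_n)C(n)\Big|=o(\rho N)\]
as $N\rightarrow\infty$, at a rate depending only on $V$ and $a$.
\end{proposition}

\begin{proof}
Enlarging $V$ enlarges $\Cor(V)$, so we may assume that $V$ affinely spans $\Q^d$. At the cost of a factor $2^k$ we may consider only functions $F_i$ with values in $[-1,1]$. By \eqref{sym} it suffices to bound $\E\sup_C|\sum_n\eta(n)\xi_nC(n)|$.

Fix $J$ for which Proposition \ref{model} holds. Let $q$ be the least positive integer with $q^J>N$, put $M:=1+\max_i\Vert v_i\Vert_\infty$, and take a prime $p\in(2Mq,4Mq]$. Then $N<|G|\ll N$, and in particular $\rho\geq|G|^{-a}$. Represent elements of $\F_p$ by integers in $(-p/2,p/2)$, and define $\varphi:G\rightarrow\Z$ by $\varphi(u):=\sum_{l=1}^Ju_lq^{l-1}$. We apply $\varphi$ to $G^d$ coordinatewise. It maps $D:=\{0,\dots,q-1\}^J$ bijectively onto $\{0,\dots,q^J-1\}$. There is no wraparound modulo $p$ for $x\in D^d$ and $s\in D$, so
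\[ \varphi(x+sv_i)=\varphi(x)+\varphi(s)v_i .\]

Use $\varphi$ to identify $[N]$ with a subset of $D$. Let $\nu=\rho^{-1}1_S$ be a random weight of density $\rho$. We may realise $\xi_s$ as $1_S(s)\zeta_s$, where the $\zeta_s\in\{0,1\}$ are independent of each other and of $S$. Put $\zeta_s:=0$ for $s\notin[N]$, and let $\psi(x,s):=1_{D^d}(x)\zeta_s$. Given a system and a point $y\in X$, define
\[ f^y_i(x,s):=F_i(T^{\varphi(x+sv_i)}y).\]
Since $\mu$ is invariant under each $T^{\varphi(x)}$,
\[ \sum_{n\leq N}\eta(n)\xi_nC(n)=\rho|G|\Big(\frac{|G|}{|D|}\Big)^d\int_X\Lambda(\eta\nu\psi;f^y)\,d\mu(y).\]
The right-hand side is $O(\rho N\Vert\eta\nu\psi\Vert)$, uniformly in $C$. As $\psi$ does not depend on $\eta$, the result follows from Proposition \ref{model}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are countably many patterns, so we may fix $V$. Write
\[ Z_N:=\sup_{C\in\Cor(V)}\Big|\sum_{n\leq N}(1_{\sr}(n)-\sigma_n)C(n)\Big| .\]
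Apply Proposition \ref{integers} on $[2^{m+1}]$, with $\rho=\sigma_{2^m}$, to the terms with $n\in[2^m,2^{m+1})\cap[N]$, setting the other $\xi_n$ equal to zero. These terms contribute at most $\delta_m2^m\sigma_{2^m}$ to $\E Z_N$, where $\delta_m\rightarrow0$. By monotonicity $\sum_{2^m\leq N}2^m\sigma_{2^m}\leq2w_N$, and $w_N\geq N^{1-a}\rightarrow\infty$. Hence $\E Z_N=o(w_N)$.

Changing one of the variables $1_{\sr}(n)$ changes $Z_N$ by at most $1$. For any $\delta>0$, the bounded differences inequality \cite{blm} gives
\[ \P(Z_N>\E Z_N+\delta w_N)\leq\exp(-2\delta^2N^{1-2a}).\]
This is summable because $a<\frac12$, and the Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
Let $\sr$ satisfy the conclusion of Theorem \ref{main}. Taking $C=1$ shows that $|\sr\cap[N]|\sim w_N$.

For (1) we may assume that the $v_i$ are distinct and that $\Vert F_i\Vert_\infty\leq1$. Put $\Pi_n:=\prod_iT^{nv_i}F_i$. If $\Vert F_0\Vert_\infty\leq1$ then $n\mapsto\int F_0\Pi_n\,d\mu$ belongs to $\Cor(V\cup\{0\})$. Therefore
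\[ \frac{1}{w_N}\sum_{n\leq N}(1_{\sr}(n)-\sigma_n)\Pi_n\rightarrow0\]
in $L^1(\mu)$, and hence in $L^2(\mu)$, since these functions are uniformly bounded. By the theorem of Tao \cite{tao}, the averages $\E_{n\in[N]}\Pi_n$ converge in $L^2(\mu)$. Since $\sigma_n$ is nonincreasing and $w_N\rightarrow\infty$, summation by parts shows that $w_N^{-1}\sum_{n\leq N}\sigma_n\Pi_n$ has the same limit. This proves (1).

For (2), Furstenberg's correspondence principle gives a $\Z^d$-system and a set $B$ with $\mu(B)>0$ such that, for every $n$, the set $\bigcap_i(A-nv_i)$ has upper Banach density at least $C(n):=\mu(\bigcap_iT^{-nv_i}B)$. By the theorem of Furstenberg and Katznelson \cite{fk}, $\liminf_N\E_{n\in[N]}C(n)>0$. Part (1) now shows that $C(n)>0$ for some $n\in\sr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Translate $V$ so that $0\in V$, and put $M:=1+\max_i\Vert v_i\Vert_\infty$. Regard $A$ as a subset of $(\Z/MN\Z)^d$, on which $\Z^d$ acts by translation. The correlation sequence obtained by taking every $F_i=1_A$ satisfies
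\[ C(n)=(MN)^{-d}\,\#\{x\in\Z^d:x+nV\subset A\}\qquad(n\in[N]).\]
The multidimensional Szemer\'edi theorem \cite{fk} and the usual averaging argument of Varnavides give $\sum_{n\leq N}C(n)\geq cN$ for large $N$, where $c=c(\delta,V)>0$. Let $\xi_n$ indicate whether $n$ is chosen. By Proposition \ref{integers} and Markov's inequality, with probability tending to $1$ we have $\sum_n\xi_nC(n)\geq c\rho N/2$ for all the sets $A$ at once.
\end{proof}

\end{document}
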